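\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}

\title[A vanishing theorem for Harris--Taylor varieties]
{A classification-free proof of a vanishing theorem for Harris--Taylor Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\fm{\mathfrak m}
\newcommand\fn{\mathfrak n}
\newcommand\fp{\mathfrak p}
\newcommand\fS{\mathfrak S}
\newcommand\bA{\mathbb A}
\newcommand\bT{\mathbb T}
\newcommand\bF{\mathbf F}
\newcommand\bQ{\mathbf Q}
\newcommand\bZ{\mathbf Z}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cO{\mathcal O}
\newcommand\cT{\mathcal T}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\GL}{GL}
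\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
We reprove Koshikawa's vanishing theorem for the non-Eisenstein mod $p$ cohomology of Harris--Taylor Shimura varieties. The proof uses neither the classification of finite simple groups nor the Galois action on torsion cohomology. It gives the vanishing in every degree but the middle one.
\end{abstract}

\maketitle

\section{Introduction}

Let $X_K$ be one of the unitary Shimura varieties of \cite{HT}, at a sufficiently small level $K$. It is smooth and projective of dimension $n-1\geq 1$ over a CM field $F$. Let $p$ be any prime, and let $\fm$ be a maximal ideal of the unramified Hecke algebra that occurs in the geometric \'etale cohomology $H^*(X_K,\ov\bF_p)$. By \cite[6.3.1]{CS}, it has an associated semisimple representation
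\[
\rho_\fm\colon \Gamma_F=\Gal(\ov F/F)\to\GL_n(\ov\bF_p).
\]
Koshikawa proved the following.

\begin{thm}[{\cite[1.7]{Kos}}]\label{old}
Assume that $\rho_\fm$ is irreducible. If $H^i(X_K,\ov\bF_p)_\fm\neq0$, then $n/2\leq i\leq 2(n-1)-n/2$.
\end{thm}

His proof combines two substantial results. One is a theorem on the Frobenius eigenvalues of torsion cohomology \cite[1.3]{Kos}, which has to be extracted from Boyer's arguments in \cite{Boy19}. The other is a bound of Guralnick and Malle on fixed spaces of semisimple elements \cite[1.5]{GM}. That bound rests on the classification of finite simple groups, through a generation theorem checked family by family.

We give a proof that needs neither result. The number $n/2$ plays no role in it, so it yields more:

\begin{thm}\label{main}
Assume that $\rho_\fm$ is irreducible. If $H^i(X_K,\ov\bF_p)_\fm\neq0$, then $i=n-1$.
\end{thm}

Here is the idea. By weak Lefschetz, a class below the middle degree forces every element of $\rho_\fm(\Gamma_{F(\zeta_p)})$ to have a repeated eigenvalue. Such a class deforms once we allow ramification at enough auxiliary places, because there are then more variables than equations. In the deformation, inertia elements act by matrices $1+ze$, where $e$ lifts any prescribed eigenprojector of a semisimple element. So repeated eigenvalues persist on the group generated by the tori $\{1+ze\}$. This group is connected and reductive, and a look at its weights gives an element with distinct eigenvalues.

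\begin{rem}
The deduction in \cite[\S3]{Kos} is shorter than this note if its two inputs are granted. The simplification is that we replace the deduction together with both inputs. The only deep result we use is Theorem \ref{charzero}, a statement in characteristic $0$ due to Harris--Taylor and Taylor--Yoshida. Results of the same kind are already the starting point of \cite{Boy19}.
\end{rem}

Theorem \ref{main} was known when $\rho_\fm$ is generic at some place \cite{CS}, \cite{Boy19}, when $[F(\zeta_p):F]>n$ \cite{Boy23}, and when $n\leq3$ or, with some exceptions, $n=5$ \cite{Kos}. We are not aware of an earlier proof in general.

Several of our tools are borrowed. The induction along Newton strata is Boyer's \cite{Boy19}, and the passage to $F(\zeta_p)$ in search of a regular semisimple element is \cite[1.10]{Kos}. Vanishing up to a bounded power of a Hecke operator also appears in \cite{AHTW}. The auxiliary places are Taylor--Wiles places in Thorne's form \cite{Tho}, and counting generators and relations over the diamond operators follows Calegari--Geraghty \cite{CG}. Lemma \ref{parahoric} is a variant of the resultant argument of Newton--Thorne \cite{NT}, proved here with the Brauer homomorphism of \cite{TV}. The weight argument in Lemma \ref{group} is classical in characteristic $0$; see \cite{Ser}.

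\section{Preliminaries}

\subsection{Setting}\label{setting}
The data are those of \cite[I.7]{HT} and \cite[\S2]{TY}. Thus $F$ contains an imaginary quadratic field $\cK$, and $G$ is a unitary similitude group attached to a division algebra of dimension $n^2$ over its center $F$. Its signatures are $(1,n-1),(0,n),\dots,(0,n)$.

For a finite place $v$ of $F$, write $p_v$ for the residue characteristic, $q_v$ for the size of the residue field, $\varpi_v$ for a uniformizer, and $\Frob_v$ for a lift of geometric Frobenius. Let $\Spl$ be the set of $v$ such that $p_v$ splits in $\cK$, omitting the places above $p$ and above the finitely many primes at which the data or $K$ are ramified. It has density one. For $v\in\Spl$, the group $G(\bQ_{p_v})$ has a factor $\GL_n(F_v)$, in which the level is $K_v=\GL_n(\cO_{F_v})$. Put
\[
d_j=\diag(\underbrace{\varpi_v,\dots,\varpi_v}_{j},1,\dots,1),\qquad T_{v,j}=[K_vd_jK_v].
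\]
We normalize $\rho_\fm$ so that $\rho_\fm(\Frob_v)$ has characteristic polynomial
\begin{equation}\label{hecke}
\sum_{j=0}^n(-1)^jq_v^{j(j-1)/2}T_{v,j}t^{n-j}
\end{equation}
modulo $\fm$. This differs from \cite{Kos} by a dual and a twist, which do not affect irreducibility. \emph{From now on, $\rho_\fm$ is irreducible.}

Choose a finite extension $E/\bQ_p$, with ring of integers $\cO$ and residue field $k$, such that the matrices $\rho_\fm(g)$ have entries and eigenvalues in $k$. For a cofinite subset $\Sigma\subset\Spl$, we also write $\fm$ for the corresponding maximal ideal of $\cO[T_{v,j}:v\in\Sigma]$. Omitting Hecke operators can only enlarge the finite-dimensional space $H^*(X_K,k)_\fm$. We fix $\Sigma$ for which this space is as large as possible. It suffices to prove Theorem \ref{main} for this space, and omitting finitely many further places does not change it.

\subsection{The Newton strata}\label{strata}
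Let $K'\subset K$ be a level and $w\in\Spl$ a place with $K'=K_{p_w}K'^{p_w}$. Then $X_{K'}$ has good reduction at $w$. Its geometric special fiber $Y_1$ has closed Newton strata
\[
Y_1\supset Y_2\supset\dots\supset Y_n\supset Y_{n+1}=\emptyset,
\]
which are stable under the Hecke correspondences away from $p_w$. Each $Y_h$ is smooth and projective of pure dimension $n-h$, and $Y_h\setminus Y_{h+1}$ is affine (\cite[III.4]{HT}, \cite{Ito}; see \cite[\S1]{Boy19}).

Let $\bT'$ be a commutative $\cO$-algebra acting by Hecke operators away from $p_w$ and containing $T_{v,j}$ for almost all $v\in\Sigma$. Let $\fn$ be a maximal ideal of $\bT'$ that agrees with $\fm$ on these $T_{v,j}$. Put
\[
W=\bigoplus_{h\geq2}H^*(Y_h,\cO)_\fn\otimes_\cO\ov\bQ_p.
\]

\begin{thm}[\cite{HT}, \cite{TY}]\label{charzero}
The $\bT'$-module $W$ embeds in a finite direct sum of modules $(\pi^{p_w})^{K'^{p_w}}$, where each $\pi$ is an irreducible admissible representation of $G(\bA_f)$. Each $\pi$ has a continuous representation $r_\pi\colon\Gamma_F\to\GL_n(\ov\bQ_p)$ lifting $\rho_\fm$ such that:
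\begin{enumerate}
\item for $v\in\Spl$, the restriction of $r_\pi$ to the Weil group at $v$ has the same semisimplification as the Langlands parameter of $\pi_v\otimes|\det|^{(1-n)/2}$;
\item the eigenvalues $\lambda_s$ of $r_\pi(\Frob_w)$ satisfy $\prod_{s\neq s'}(\lambda_s-q_w\lambda_{s'})=0$.
\end{enumerate}
\end{thm}

\begin{proof}
We explain how to read this from \cite{TY}. At Iwahori level at $w$, the special fiber has a smooth closed stratum $Y'_h$ with a finite surjection onto $Y_h$. So the rational cohomology of $Y_h$ embeds in that of $Y'_h$. The alternating sum of the latter is computed in \cite[\S4]{TY}, from \cite[V.5.4]{HT}, in terms of the representations $\pi$ in the cohomology of the generic fiber. By purity there is no cancellation in this sum.

A representation $\pi$ belonging to $\fm$ has a discrete base change to $\GL_n$ \cite[\S2]{TY}. This is cuspidal, since a residual one would make $\rho_\fm$ reducible. Then \cite[VI.2.1, VII.1.9]{HT} give $r_\pi$ and (1). By \cite[\S4]{TY}, such a $\pi$ contributes to a stratum of codimension $h-1$ only in degree $n-h$, and only if $\pi_w$ is induced from a representation having a twisted Steinberg factor of size $h$. This gives (2). It also makes the weight spectral sequence, localized at $\fm$, degenerate at $E_1$. Hence the localized cohomology of $Y'_h$ is a subquotient of that of the generic fiber, which is a semisimple module for the full Hecke algebra away from $p_w$.
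\end{proof}

\begin{lem}\label{lefschetz}
Let $J\subset\bT'$ be the annihilator of $W$. Then $J^{2n}$ kills $H^i(X_{K'},k)_\fn$ for $i<n-1$.
\end{lem}

\begin{proof}
Localize everything at $\fn$. By Artin vanishing on $Y_h\setminus Y_{h+1}$, restriction $H^j(Y_h)\to H^j(Y_{h+1})$ is injective for $j<n-h$, and the Gysin map $H^{j-2}(Y_{h+1})\to H^j(Y_h)$ is surjective for $j>n-h$. This holds with coefficients $k$, $\cO$ or $E/\cO$.

We show by descending induction on $h\geq 2$ that $J^{n+1-h}$ kills $H^*(Y_h,\cO)$ and $H^*(Y_h,E/\cO)$. The case $h=n+1$ is trivial. Consider the exact sequence
\[
0\to H^{j-1}(Y_h,\cO)\otimes E/\cO\to H^{j-1}(Y_h,E/\cO)\to H^{j}(Y_h,\cO)_{\mathrm{tors}}\to0.
\]
The last term is a subquotient of $H^{j-1}(Y_{h+1},E/\cO)$ if $j\leq n-h$, and of $H^{j-2}(Y_{h+1},\cO)$ if $j>n-h$. So $J^{n-h}$ kills it. Since $J$ kills $H^*(Y_h,\cO)$ modulo torsion, the induction step follows. Thus $J^{2n-2}$ kills $H^i(Y_2,k)$, which contains $H^i(Y_1,k)=H^i(X_{K'},k)$.
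\end{proof}

\subsection{Auxiliary places}\label{aux}
Let $L>1$ be a power of $p$, and let $v\in\Sigma$ satisfy $q_v\equiv1\bmod L$. Suppose that the characteristic polynomial of $\rho_\fm(\Frob_v)$ is written as $P'P''$, with $P',P''\in k[t]$ monic and coprime, of positive degrees $a$ and $n-a$.

Let $K_{0,v}\subset K_v$ consist of the matrices that are block upper triangular of type $(a,n-a)$ modulo $\varpi_v$. Let $\Delta_v$ be the quotient of order $L$ of $(\cO_{F_v}/\varpi_v)^\times$. The determinant of the second block gives a surjection $K_{0,v}\to\Delta_v$, with kernel $K_{1,v}$. Choose $\tau_v$ in the inertia group at $v$ whose image $\gamma_v\in\Delta_v$ under class field theory is a generator, and put $y_v=\gamma_v-1\in\cO[\Delta_v]$.

At either level, let $U_{v,j}$ be the double coset of $d_j$, for $1\leq j\leq n$. These operators commute with each other and with $\Delta_v$, because double cosets of positive elements multiply as in the Levi subgroup \cite[6.12]{BK}. The same coset representatives serve at both levels.

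Write $\sigma_j$ for the $j$th elementary symmetric polynomial, and put
\[
u_j=\begin{cases}\sigma_j(x_1,\dots,x_a)&(j\leq a),\\ x_1\cdots x_a\,\sigma_{j-a}(x_{a+1},\dots,x_n)&(j>a).\end{cases}
\]
Let $\ov U_{v,j}\in k$ be the value of $u_j$ at the roots of $P'$ followed by those of $P''$.

\begin{lem}\label{parahoric}
Fix a level away from $v$, and let $H$ and $H_0$ be the cohomology with coefficients in $k$ at levels $K_v$ and $K_{0,v}$. The trace map identifies the generalized eigenspace of $H_0$ where $U_{v,j}=\ov U_{v,j}$ for all $j$ with the generalized eigenspace of $H$ where the $T_{v,j}$ take the values given by $\fm$.
\end{lem}

\begin{proof}
Hecke operators between these levels are invariant matrices indexed by $\GL_n(F_v)/K_v$ and $\GL_n(F_v)/K_{0,v}$. Restrict these matrices to the fixed points of the diagonal subgroup $\mu_p^n$. This respects composition, as the other orbits have size divisible by $p$. The fixed points are the diagonal lattices, equipped in the second case with a coordinate subspace of dimension $a$ modulo $\varpi_v$. They span
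\[
A=k[x_1^{\pm1},\dots,x_n^{\pm1}]\qquad\text{and}\qquad\bigoplus_{S\subset\{1,\dots,n\},\ |S|=a}A.
\]
By the affine Bruhat decomposition, restriction identifies the Hecke operators with the $\bZ^n\rtimes\fS_n$-equivariant maps between these spaces.

In particular, $Z=A^{\fS_n}$ acts on $H$, and $Z_0=A^{\fS_a\times\fS_{n-a}}$ acts on $H_0$. Here $u\in Z_0$ multiplies the summand $S$ by the translate $u_S$ of $u$ under a permutation taking $\{1,\dots,a\}$ to $S$. We have $T_{v,j}=\sigma_j(x_1,\dots,x_n)$ and $U_{v,j}=u_j$. The pullback $\res\colon H\to H_0$ and the trace $\tr\colon H_0\to H$ come from the sum map and the diagonal map, so they are $Z$-linear. Write
\[
\prod_{s\leq a<s'}(x_s\otimes1-1\otimes x_{s'})=\sum_\nu f_\nu\otimes f'_\nu\in Z_0\otimes Z_0.
\]
Then
\begin{equation}\label{identities}
\tr\circ u\circ\res=\sum_Su_S,\qquad
\sum_\nu f_\nu\circ\res\circ\tr\circ f'_\nu=\prod_{s\leq a<s'}(x_s-x_{s'}).
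\end{equation}
The second identity holds because $\prod_{s\in S,\,s'\notin S'}(x_s-x_{s'})=0$ for $S\neq S'$.

Let $\fp\subset Z_0$ be the maximal ideal given by $(P',P'')$. We must show that $\tr\colon H_{0,\fp}\to H_{\fp\cap Z}$ is bijective. Coprime factorizations lift uniquely by Hensel's lemma, so $Z$ and $Z_0$ have the same image in $\End(H_{0,\fp})$. The kernel is therefore stable under the $f'_\nu$. By \eqref{identities}, it is killed by $\prod(x_s-x_{s'})\notin\fp$, so it is zero.

For surjectivity, take $u\equiv1\bmod\fp$ lying in a high power of every other maximal ideal above $\fp\cap Z$. Then $u\circ\res$ maps $H_{\fp\cap Z}$ into $H_{0,\fp}$. Exactly one $S$ selects the roots of $P'$, so $\sum_Su_S\equiv1\bmod\fp\cap Z$. Thus $\tr\circ u\circ\res$ is invertible on $H_{\fp\cap Z}$.
\end{proof}

\begin{lem}\label{inertia}
Let $\pi$ be as in Theorem \ref{charzero}. Suppose that $f\in\pi_v^{K_{1,v}}$ is an eigenvector of $y_v$, with eigenvalue $y$, and of the $U_{v,j}$, with eigenvalues lifting $\ov U_{v,j}$. Let $e$ be the spectral projector of $r_\pi(\Frob_v)$ for the eigenvalues that lift roots of $P''$. Then the semisimple part of $r_\pi(\tau_v)$ is $1+ye$.
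\end{lem}

\begin{proof}
Let $\delta$ be the character of $\Delta_v$ on $f$. Vectors fixed by the pro-$p_v$ Iwahori subgroup inject into the Jacquet module. So $\pi_v$ embeds in the normalized principal series of characters $\chi_1,\dots,\chi_n$, where $\chi_s$ is unramified for $s\leq a$ and restricts to $\delta$ on units for $s>a$. If $\delta=1$, then $y=0$ and $r_\pi(\tau_v)$ is unipotent, as required.

Let $\delta\neq1$. By the Bruhat decomposition, the function $f$ is supported on the product of the upper triangular subgroup and $K_{0,v}$, so $f(1)\neq0$. For $j\leq a$, use the usual upper triangular coset representatives of $U_{v,j}$. They have diagonal entries $\varpi_v$ on a subset $I\subset\{1,\dots,a\}$ of size $j$ and $1$ elsewhere. For each $I$ there are $q_v^{\sum_{s\in I}(n-s)-j(j-1)/2}$ of them, and $f$ takes the value $f(1)\prod_{s\in I}q_v^{s-(n+1)/2}\chi_s(\varpi_v)$ on each. So the eigenvalue of $U_{v,j}$ is
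\[
q_v^{-j(j-1)/2}\sigma_j(\alpha_1,\dots,\alpha_a),\qquad\alpha_s=q_v^{(n-1)/2}\chi_s(\varpi_v).
\]
Hence $\alpha_1,\dots,\alpha_a$ lift the roots of $P'$.

By Theorem \ref{charzero}(1), $r_\pi$ is the sum of two $\Frob_v$-stable generalized eigenspaces of inertia, with characters $1$ and $\delta$. On the first, $\Frob_v$ has eigenvalues $\alpha_1,\dots,\alpha_a$. So the first is the kernel of $e$ and the second is its image.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{A group-theoretic lemma}
Call $e\in M_n(k)$ an \emph{eigenprojector} if it is an idempotent in $k[g]$ for some semisimple $g\in\rho_\fm(\Gamma_{F(\zeta_p)})$. We write $\disc$ for the discriminant of the characteristic polynomial of a matrix.

\begin{lem}\label{group}
There are eigenprojectors $\ov e_1,\dots,\ov e_m$, different from $0$ and $1$, such that
\[
\disc\bigl((1+z_1\ov e_1)\cdots(1+z_m\ov e_m)\bigr)\neq0\quad\text{in }k[z_1,\dots,z_m].
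\]
\end{lem}

\begin{proof}
Put $V=\ov\bF_p^n$, and let $N$ be the group generated by the semisimple elements of $\rho_\fm(\Gamma_{F(\zeta_p)})$. The group $\rho_\fm(\Gamma_F)/N$ has a normal $p$-subgroup with cyclic quotient, and so do its subgroups. An irreducible projective representation of such a group over $\ov\bF_p$ has dimension one. Indeed, the normal $p$-subgroup lifts uniquely to a linear action, its fixed space is nonzero and stable, and the cyclic quotient has an eigenline there. By Clifford theory, $V$ is thus a sum of pairwise nonisomorphic simple $N$-modules.

Let $\cH\subset\GL(V)$ be the group generated by the images of the cocharacters $t\mapsto1+(t-1)e$, for all eigenprojectors $e$. It is closed and connected \cite[2.2]{Bor}. It contains $N$ and preserves every $N$-submodule. So $V$ is a sum of pairwise nonisomorphic simple $\cH$-modules, and $\cH$ is reductive.

Fix a maximal torus $\cT\subset\cH$, and consider its cocharacters $\mu$ whose weights on $V$ lie in $\{0,1\}$. They are permuted by the Weyl group, and their conjugates generate $\cH$. For each root $\alpha$, one of them has $\langle\alpha,\mu\rangle\neq0$. Otherwise they would all be orthogonal to the Weyl orbit of $\alpha$, and $\cH$ would map trivially to the simple factor of its adjoint group that has $\alpha$ as a root.

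If $\lambda$ is a weight of $V$, so is its reflection $s_\alpha\lambda$, and therefore
\[
\langle\lambda,\alpha^\vee\rangle\langle\alpha,\mu\rangle=\langle\lambda-s_\alpha\lambda,\mu\rangle\in\{0,\pm1\}.
\]
Thus $|\langle\lambda,\alpha^\vee\rangle|\leq1$ for all $\alpha$, that is, $\lambda$ is minuscule. The weights of each simple summand of $V$ then form a single Weyl orbit, each with multiplicity one. Distinct summands have distinct highest weights, hence disjoint orbits. So $V$ has $n$ distinct weights, and a general element of $\cT$ has $n$ distinct eigenvalues. Write it as a product of generators of $\cH$ and discard the scalar factors.
\end{proof}

\subsection{Deforming the lowest cohomology group}
Poincar\'e duality replaces $\rho_\fm$ by $\rho_\fm^\vee(1-n)$, which is again irreducible. So it is enough to treat the degrees below $n-1$. Let $i$ be minimal with $H^i(X_K,k)_\fm\neq0$, and suppose that $i<n-1$. Put $b=\dim H^{i+1}(X_K,k)_\fm$.

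Fix a power $c\geq2n$ of $p$, put
\[
D=n(n-1),\qquad C=c\sum_{\nu=0}^D(D-\nu)p^\nu,
\]
and fix a power $L>cC$ of $p$.

Take $\ov e_l\in k[g_l]$, $1\leq l\leq m$, as in Lemma \ref{group}. Since $g_l$ has order prime to $p$, it lies in $\rho_\fm(\Gamma_{F(\zeta_L)})$. By Chebotarev's theorem, there is a finite set $Q_l\subset\Sigma$ of more than $bL^m$ places $v$ with $q_v\equiv1\bmod L$ and $\rho_\fm(\Frob_v)=g_l$, for suitable decomposition groups. We choose all these places above distinct primes, and put $Q=\bigsqcup_lQ_l$. At $v\in Q_l$ we apply \S\ref{aux}, where $P'$ and $P''$ are the characteristic polynomials of $g_l$ on the kernel and the image of $\ov e_l$.

This gives levels $K_1\subset K_0\subset K$ and a Galois cover $X_{K_1}\to X_{K_0}$ with group $\Delta=\prod_{v\in Q}\Delta_v$. Let $\bT$ be the polynomial algebra over $\cO[\Delta]$ on the $U_{v,j}$ for $v\in Q$, and the $T_{v,j}$ for $v\in\Sigma$ with $p_v$ not below $Q$. Let $\fn$ be its maximal ideal given by $\fm$, $U_{v,j}=\ov U_{v,j}$ and $y_v=0$. Put
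\[
M=H^i(X_{K_1},k)_\fn.
\]

\begin{prop}\label{large}
There are places $v_l\in Q_l$ such that $(y_{v_1}\cdots y_{v_m})^{L-1}M\neq0$.
\end{prop}

\begin{proof}
By Lemma \ref{parahoric} and the choice of $\Sigma$, we have $H^*(X_{K_0},k)_\fn\cong H^*(X_K,k)_\fm$. Consider the Hochschild--Serre spectral sequence of the cover, localized at $\fn$. As $\Delta$ is a $p$-group, every nonzero $k[\Delta]$-module has nonzero invariants. It follows that $M$ is the lowest nonzero group in $H^*(X_{K_1},k)_\fn$, and that $H^1(\Delta,M)$ embeds in $H^{i+1}(X_{K_0},k)_\fn$.

So a minimal presentation of the dual $M^\vee$ over $k[\Delta]=k[y_v:v\in Q]/(y_v^L)$ has at most $b$ relations. Killing all generators but one, we get a quotient $k[\Delta]/(f_1,\dots,f_b)$ of $M^\vee$, where the $f_j$ have no constant term.

For $\xi=(\xi_v)\in\ov\bF_p^{\,Q}$, consider the homomorphism
\[
k[\Delta]\to\ov\bF_p[t_1,\dots,t_m]/(t_1^L,\dots,t_m^L),\qquad y_v\mapsto\xi_vt_l\quad(v\in Q_l).
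\]
It kills all the $f_j$ if $\xi$ satisfies at most $bL^m$ equations, one for each $j$ and each nonconstant monomial in the $t_l$. Each equation is homogeneous in every block $(\xi_v)_{v\in Q_l}$, and has positive degree in some block. Assign it to the last such block, and solve for the blocks in order. At each step there are fewer equations than unknowns, all homogeneous of positive degree, so there is a nonzero solution.

Choose $v_l\in Q_l$ with $\xi_{v_l}\neq0$. Then $(y_{v_1}\cdots y_{v_m})^{L-1}$ has nonzero image, so it does not lie in $(f_1,\dots,f_b)$.
\end{proof}

\subsection{The Galois representation}
Let $R$ be the quotient of the image of $\bT$ in $\End(M)$ by the ideal $\{x:x^c=0\}$. It is a finite local $k$-algebra with residue field $k$.

\begin{prop}\label{galois}
There is a continuous lift $\rho\colon\Gamma_F\to\GL_n(R)$ of $\rho_\fm$ such that:
\begin{enumerate}
\item for $v\in Q_l$, we have $\rho(\tau_v^c)=1+y_v^ce_v$, with $e_v$ an idempotent lifting $\ov e_l$;
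\item $\disc\rho(g)=0$ for all $g\in\Gamma_{F(\zeta_p)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $w\in\Sigma$ with $p_w$ not below $Q$. Apply \S\ref{strata} to $K'=K_1$, the algebra $\bT'\subset\bT$ obtained by omitting the operators above $p_w$, and the ideal $\fn\cap\bT'$. Let $R_w\subset\End(W)$ be the $\cO$-algebra generated by $\Delta$ and the $T_{v,j}\in\bT'$. Since $c\geq2n$, Lemma \ref{lefschetz} shows that the annihilator of $W$ maps to zero in $R$. So we have a homomorphism $R_w\to R$.

The ring $R_w$ is local and finite flat over $\cO$, with residue field $k$. It is reduced by Theorem \ref{charzero}. Each of its $\ov\bQ_p$-points comes from an eigenvector of $\bT'$ in $W$, hence from some $\pi$. By Chebotarev's theorem, the product of the resulting $r_\pi$ has traces in $R_w$. A representation with absolutely irreducible reduction over a finite field descends to such a ring of traces \cite[Th\'eor\`eme 2]{Car}. So we get a lift $\rho_w\colon\Gamma_F\to\GL_n(R_w)$ of $\rho_\fm$ that specializes to the $r_\pi$. Fix one $w$, and let $\rho$ be the image of $\rho_w$ over $R$.

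For $v\in Q_l$, Hensel's lemma lifts $P'P''$ to a factorization of the characteristic polynomial of $\rho_w(\Frob_v)$. Let $e_v$ be the projector belonging to the second factor. By Lemma \ref{inertia}, the matrices $\rho_w(\tau_v)$ and $1+y_ve_v$ commute, and the $n$th power of their difference is zero. Indeed, both identities can be checked at the $\ov\bQ_p$-points of $R_w$. Taking $c$th powers over $R$, which has characteristic $p$, gives (1).

For (2), Chebotarev's theorem lets us assume that $g=\Frob_{w'}$, where $w'\in\Sigma$, $p_{w'}$ is not below $Q$, and $q_{w'}\equiv1\bmod p$. Over $R$, the representations $\rho$ and $\rho_{w'}$ have the same characteristic polynomials, since both give \eqref{hecke} at almost all $v\in\Sigma$. The product in Theorem \ref{charzero}(2) is a polynomial over $\bZ$ in the coefficients of the characteristic polynomial. It vanishes for $\rho_{w'}(\Frob_{w'})$, and modulo $p$ it is the discriminant up to sign.
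\end{proof}

\subsection{Conclusion}
With $v_1,\dots,v_m$ as in Proposition \ref{large}, put
\[
\Phi=\disc\bigl((1+z_1e_{v_1})\cdots(1+z_me_{v_m})\bigr)\in R[z_1,\dots,z_m].
\]
This polynomial has degree at most $D$ in each variable. By Lemma \ref{group}, one of its coefficients is a unit.

Each $\tau_v$ lies in $\Gamma_{F(\zeta_p)}$, and $\rho(\tau_v^{cp^\nu})=1+y_v^{cp^\nu}e_v$ for $\nu\geq 0$. So, by Proposition \ref{galois}, $\Phi$ vanishes whenever each $z_l$ is one of
\[
y_{v_l}^c,\quad y_{v_l}^{cp},\quad\dots,\quad y_{v_l}^{cp^D}.
\]
As $y_{v_l}$ is nilpotent, the Vandermonde determinant of these $D+1$ elements is a unit times $y_{v_l}^C$. Cramer's rule, applied in each variable, shows that $(y_{v_1}\cdots y_{v_m})^C$ kills every coefficient of $\Phi$. It is therefore zero in $R$, which means that $(y_{v_1}\cdots y_{v_m})^{cC}M=0$. Since $cC\leq L-1$, this contradicts Proposition \ref{large}. Theorem \ref{main}, and with it Theorem \ref{old}, follows. \qed

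\end{document}
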